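\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand\R{\mathbb{R}}
\newcommand\E{\mathbb{E}}
\newcommand\F{\mathcal{F}}
\newcommand\HH{\mathcal{H}}
\newcommand\eps{\varepsilon}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\TV}{TV}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title[Tame functions and differences of convex functions]{Tame Lipschitz functions as differences of convex functions and connections to semi-martingales}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every Lipschitz function on $\R^n$ which is semialgebraic, or more generally definable in an o-minimal structure, is the difference of two convex Lipschitz functions. It follows that a definable function maps semi-martingales to semi-martingales if and only if it is locally Lipschitz.

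We measure a function by the variation of its discrete Doob compensators along martingales. This variation is bounded by induction on the dimension, using convex combinations of Tanaka-type estimates over level sets.

In particular, the distance function of every definable set is a difference of convex functions. We also show that this can fail for the graph of a difference of convex functions of two variables, which answers a question of Pokorn\'y and Zaj\'\i\v cek.
\end{abstract}

\maketitle

\section{Introduction}

Throughout the paper we fix an o-minimal structure on the real field and call its sets and functions \emph{definable}. The basic example consists of the semialgebraic sets, i.e.\ the finite unions of sets given by finitely many polynomial equations and inequalities. A larger one contains all bounded subanalytic sets and the graph of the exponential function. A family $(f_a)$, indexed by a definable subset of some $\R^p$, is called definable if $(a,x)\mapsto f_a(x)$ is. The facts we need are collected in the Appendix.

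\begin{definition}
(see, e.g., \cite{Hart59, VeZa89}) A function $f$ on an open convex subset of $\R^n$ is called {\sffamily DC} if it is the difference of two convex functions. We say that $\Phi$ {\sffamily controls} $f$ if $\Phi+f$ and $\Phi-f$ are both convex.
\end{definition}

Thus $f$ is DC if and only if some $\Phi$ controls it, and such a $\Phi$ is itself convex.

DC functions form the standard class of non-smooth functions in stochastic calculus. They map semi-martingales to semi-martingales \cite{Meye76} and obey an It\^o--Tanaka formula \cite{Boul81}. In one variable it is easy to recognize them, since the derivative has to be locally of bounded variation. In several variables the property is usually established case by case. It is known for $C^{1,1}$ functions, for compositions and for continuous selections of finitely many DC functions \cite{Hart59, VeZa89}, for eigenvalues of symmetric matrices (see \cite{BaBo11}), and for value functions of certain quadratic programs \cite{NoPR19}. In applications it may have to be assumed and then checked on examples, as is done for projections onto convex sets in \cite{Huan26}.

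Most non-smooth functions met in practice are definable. Locally Lipschitz definable functions are known to share some of the regularity of DC functions. They are semismooth \cite{BoDL09}, their gradients are locally of bounded variation, and by the monotonicity theorem they are DC on every line. This leads to the question whether they are DC. To our knowledge it has been open even for semialgebraic functions. Our main aim is to answer it in every dimension and for every o-minimal structure.

\begin{theorem}\label{main}
For a definable function $f:\R^n\to\R$ the following are equivalent.
\begin{enumerate}
\item $f$ is locally Lipschitz.
\item $f$ is DC.
\item $f(X)$ is a semi-martingale for every $\R^n$-valued semi-martingale $X=(X_t)_{0\le t\le T}$.
\end{enumerate}
\end{theorem}

The implications $(2)\Rightarrow(3)\Rightarrow(1)$ are classical and do not involve definability. The new implication is $(1)\Rightarrow(2)$. We prove it in a global and uniform form.

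\begin{theorem}\label{uniform}
Let $(f_a)$ be a definable family of $1$-Lipschitz functions on $\R^n$. There is a constant $C$ such that each $f_a$ is the difference of two convex $C$-Lipschitz functions on $\R^n$.
\end{theorem}

For a semialgebraic function, $C$ therefore depends only on $n$ and on the number and the degrees of the polynomials describing the graph. The theorem applies, for instance, to the coordinates of the nearest point map onto any closed convex definable set. We do not claim that the two convex functions are definable.

\medskip

We now turn to distance functions. For a non-empty closed set $F\subseteq\R^n$ write $d_F=\dist(\cdot,F)$. The function $d_F^2$ is always DC, but $d_F$ need not be (see \cite{BaBo11}). By Theorem \ref{uniform}, $d_F$ is DC whenever $F$ is definable, whatever its singularities.

Pokorn\'y and Zaj\'\i\v cek \cite{PoZa20} proved that $d_F$ is DC if $F$ is the graph of a DC function of one variable, or of a semiconcave function of several variables. They left open the case of a DC function of several variables. A related question concerns WDC sets, the sublevel sets of DC functions at weakly regular values, for which curvature measures and kinematic formulas were obtained in \cite{PoRa13, FuPR17}. It asks whether the distance function of such a set can always serve as its defining DC function. This is true in the plane \cite{PoZa21}. Both questions have a negative answer in all higher dimensions.

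\begin{theorem}\label{counter}
For $n\ge3$ there is a function $g:\R^{n-1}\to\R$ with $g(0)=0$, which is the difference of two convex Lipschitz functions and has the following property. If $F$ is the graph or the hypograph of $g$, then $d_F$ is not DC on any ball around the origin.
\end{theorem}

Our approach takes one ingredient from the proof of the Bichteler--Dellacherie Theorem by Beiglb\"ock, Schachermayer and Veliyev \cite{BeSV11}. They decide whether a process has a decomposition by looking at the total variation of its discrete Doob compensators. We consider the same quantity for a function, testing it along all martingales at once.

\begin{remark}
Several other ideas are borrowed. The link between control functions and martingales in Lemma \ref{criterion} is a Burkholder-type argument, used for quadratic forms on Banach spaces by Kalton, Konyagin and Vesel\'y \cite{KaKV08}. The proof of Lemma \ref{frames} selects points in a fibre at which derivatives are nearly maximal, a device familiar from the Yomdin--Gromov parametrization theorem (see \cite{PiWi06}). We also rely on the decomposition of definable sets into quasi-convex pieces \cite{Kurd92, KuPa06}.
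\end{remark}

\section{The idea of the proof}

By a \emph{finite martingale} we mean an $\R^n$-valued martingale $M=(M_j)_{j=0}^m$ on a finite filtered probability space with trivial $\F_0$. For $f:\R^n\to\R$, the predictable part $A$ in the Doob decomposition of $f(M)$ is given by
$$A_0=0,\qquad A_j-A_{j-1}=\E[f(M_j)-f(M_{j-1})\,|\,\F_{j-1}].$$
We put $\TV(f,M)=\E\sum_{j=1}^m|A_j-A_{j-1}|$ and denote by $V(f)\in[0,\infty]$ the smallest constant such that
$$\TV(f,M)\le V(f)\,\E|M_m-M_0|$$
for all non-constant finite martingales. As in \cite{BeSV11} there are two cases.

\emph{Case 1: $V(f)$ is finite.} Then the compensators give an explicit formula for a control function, and $f$ is DC. We have to show that definable Lipschitz functions fall under this case.

Suppose this is known in dimension $n-1$. A definable hypersurface consists, up to a negligible set, of finitely many pieces of Lipschitz graphs $\{y=\theta(z)\}$. For $\rho=y-\theta(z)$ we have $V(\rho)<\infty$. Now $|\rho(M)|$ is the sum of the gains of the strategy $\sign\rho(M)$, traded on $\rho(M)$, and of an increasing process, the local time of $M$ on the graph. So this local time is bounded as well. Taking a convex combination of these bounds over the level sets of a bounded definable function $h$, we control any drift which is dominated by the quadratic form
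$$Q(h)=\frac{\nabla h\otimes\nabla h}{|\nabla h|}.$$
Here $Q(h)=0$ where $\nabla h$ vanishes or does not exist.

It remains to dominate the Hessian of $f$ by finitely many forms $Q(h)$. The obvious choice $h=\partial_if$ accounts in general only for the eigenvalues of the largest order of magnitude. To reach the smaller ones we restrict $\nabla f$ to suitable hypersurfaces and iterate.

\emph{Case 2: $V(f)$ is infinite, already for martingales in arbitrarily small balls around some point.} Then $f$ is not DC near this point. For Theorem \ref{counter} we take a long piece of a cylinder and give it two families of about $N$ creases, each of angle about $1/N$. The surface then has a control function with bounded slope. The creases cross in about $N^2$ peaks, and each peak is a nearest point for a different point of the axis. A random walk on the axis therefore meets $N^2$ kinks of size $1/N$ in the distance function.

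\medskip

In the next section we make Case 1 precise. It will be convenient to express the bounds on local times as lower bounds on Hessians of convex functions.

\section{Two preliminary domination results}

We write $D^2f$ for the distributional Hessian and $\nabla^2f$ for the pointwise one. Inequalities between symmetric matrices, or measures with such values, are meant in the sense of quadratic forms. Recall that a continuous function $\Psi$ on $\R^n$ is convex if and only if $D^2\Psi$ is a positive semidefinite Radon measure. A \emph{hypersurface} is an embedded $C^2$ submanifold $\Gamma$ of dimension $n-1$, possibly empty and not necessarily closed. If $\nu$ is its unit normal, we set
$$\mu_\Gamma=\nu\otimes\nu\;\HH^{n-1}|_\Gamma .$$
Constants $C$ may change from line to line. They may depend on the definable family at hand, but never on its parameter $a$, which we often suppress.

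\begin{proposition}\label{walls}
Let $n\ge2$ and assume that Theorem \ref{uniform} holds in dimension $n-1$.
\begin{enumerate}
\item For every definable family $(\Gamma_a)$ of hypersurfaces in $\R^n$ there are a constant $C$ and convex $C$-Lipschitz functions $\Psi_a$ such that
$$D^2\Psi_a\ge\mu_{\Gamma_a}.$$
Moreover $\Psi_a(0)=0$, and $\Psi_a(x)$ is a Borel function of $(a,x)$.
\item For every definable family of functions $h_a:\R^n\to[-1,1]$ there are a constant $C$ and convex $C$-Lipschitz functions $\Psi_a$ such that
$$D^2\Psi_a\ge Q(h_a)\,dx.$$
\end{enumerate}
\end{proposition}

We prepare the proof with two lemmas, in which definability plays no role. The first one turns a bound on compensators into a canonical control function. Because this function depends measurably on $f$, we shall be able to average it.

\begin{lemma}\label{criterion}
Let $f:\R^n\to\R$ be continuous. If a $C$-Lipschitz function controls $f$, then $V(f)\le C$. Conversely, if $V(f)\le C$, then
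\begin{equation}\label{bellman}
\Phi_f(x)=\inf\big\{C\,\E|M_m|-\TV(f,M):\ M\text{ a finite martingale},\ M_0=x\big\}
\end{equation}
is $C$-Lipschitz and controls $f$. For fixed $C$, the map $(f,x)\mapsto\Phi_f(x)$ is upper semicontinuous with respect to locally uniform convergence of $f$.
\end{lemma}

\begin{proof}
If $\Phi$ controls $f$, Jensen's inequality gives $|A_j-A_{j-1}|\le\E[\Phi(M_j)-\Phi(M_{j-1})\,|\,\F_{j-1}]$. Hence
\begin{equation}\label{easy}
\TV(f,M)\le\E\,\Phi(M_m)-\Phi(M_0)\le\Lip(\Phi)\,\E|M_m-M_0|.
\end{equation}

Now let $V(f)\le C$. The constant martingale shows that $\Phi_f(x)\le C|x|$, and the definition of $V(f)$ shows that $\Phi_f(x)\ge-C|x|$. Let $x=tx'+(1-t)x''$ with $0<t<1$. Consider the martingales which first jump from $x$ to $x'$ or $x''$, and then follow arbitrary finite martingales started at these points. Taking the infimum over the latter, we obtain
$$\Phi_f(x)\le t\Phi_f(x')+(1-t)\Phi_f(x'')-\big|tf(x')+(1-t)f(x'')-f(x)\big|.$$
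So $\Phi_f$ controls $f$. Being convex and bounded above by $C|x|$, it is $C$-Lipschitz.

Finally, for a fixed finite martingale $M$ with $M_0=0$, the expression $C\,\E|x+M_m|-\TV(f,x+M)$ is continuous in $(f,x)$. An infimum of continuous functions is upper semicontinuous.
\end{proof}

In particular, the conclusion of Theorem \ref{uniform} is equivalent to $\sup_aV(f_a)<\infty$.

Put $\|f\|=\Lip(f)+V(f)$. By its definition, this seminorm is lower semicontinuous under pointwise convergence. It does not change if $f$ is replaced by $rf((\cdot-x_0)/r)$, and $\|f\circ P\|\le|P|\,\|f\|$ for linear maps $P$. For a Lipschitz function of one variable, $V(f)$ is at most the total variation of $f'$.

\begin{lemma}\label{tanaka}
Let $G:\R^q\to\R$ be convex and $L$-Lipschitz, and let $\Phi_i$ control $f_i$ for $i=1,\dots,q$. Then $G(f_1,\dots,f_q)+L\sum_i\Phi_i$ is convex. Moreover
$$\|G(f_1,\dots,f_q)\|\le2L\sum_i\|f_i\|.$$
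\end{lemma}

\begin{proof}
The function $G$ is a supremum of affine functions whose slopes $p$ satisfy $|p_i|\le L$, and each $p_if_i+L\Phi_i$ is convex. This proves the first assertion. It follows that $G(f_1,\dots,f_q)+2L\sum_i\Phi_i$ controls $G(f_1,\dots,f_q)$. The estimate now follows from Lemma \ref{criterion}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{walls}]
(1) The relatively open sets $\{|\nu_k|>1/(2\sqrt n)\}$, $k=1,\dots,n$, cover $\Gamma$. We may add up the functions obtained for each of them. So we assume that $|\nu_n|>1/(2\sqrt n)$ on $\Gamma$, and write $x=(z,y)\in\R^{n-1}\times\R$.

Vertical lines meet $\Gamma$ transversally, hence in discrete sets. By (A3) these sets are finite, of uniformly bounded cardinality. Listing their points in increasing order, we write $\Gamma$ as the union of the graphs of finitely many definable functions $\theta$.

After removing a set of dimension at most $n-2$ from its domain, each $\theta$ is $C^2$ on an open set. There $|\nabla\theta|\le2\sqrt n$. Split this open set into the pieces provided by (A5). On each piece $P$ the function $\theta$ is $L$-Lipschitz, where $L$ depends only on $n$. The part of $\Gamma$ above a definable set of dimension at most $n-2$ is $\HH^{n-1}$-null. It is therefore enough to treat the graph $\Sigma$ of $\theta$ over the interior $P^\circ$ of a single piece. All these constructions are definable in $a$, and the number of pieces does not depend on $a$.

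Extend $\theta|_P$ to $\R^{n-1}$ by
$$\bar\theta(z)=\inf_{w\in P}\big(\theta(w)+L|z-w|\big),$$
and let $\bar\theta=0$ if $P$ is empty. This is a definable family of $L$-Lipschitz functions, so $V(\bar\theta_a)\le C$ by assumption. Let $\Phi_a$ be the control function \eqref{bellman} of $\bar\theta_a$. The map $a\mapsto\bar\theta_a\in C(\R^{n-1})$ is Borel because all its evaluations are. Hence $\Phi_a(z)$ is Borel in $(a,z)$.

Put $\rho(z,y)=y-\bar\theta(z)$ and
$$\Psi(z,y)=|\rho(z,y)|+\Phi(z).$$
By Lemma \ref{tanaka} this function is convex, and its Lipschitz constant is bounded independently of $a$. On $P^\circ\times\R$ the function $\rho$ is $C^2$, with $|\nabla\rho|\ge1$ and zero set $\Sigma$. On this open set we thus have
$$D^2|\rho|=\sign(\rho)\,\nabla^2\rho\,dx+2|\nabla\rho|\,\mu_\Sigma .$$
Since $D^2\Psi$ and $D^2\Phi$ are positive semidefinite and $\Sigma$ is Lebesgue-null,
$$D^2\Psi\ge(D^2\Psi)|_\Sigma\ge2\mu_\Sigma .$$
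It remains to subtract the constant $\Psi(0)$.

\medskip

(2) Let $O_a$ be the open set of points near which $h_a$ is $C^2$ with non-zero gradient. Then $Q(h_a)=0$ almost everywhere outside $O_a$. The sets $\Gamma_{a,s}=O_a\cap\{h_a=s\}$ form a definable family of hypersurfaces. Let $\Psi_{a,s}$ be given by (1), and define
$$\Psi_a=\int_{-1}^1\Psi_{a,s}\,ds.$$
This function is convex and $2C$-Lipschitz. For a test function $\varphi\ge0$ and $\xi\in\R^n$, Fubini's theorem and the coarea formula yield
$$\int\Psi_a\,\partial_\xi^2\varphi\,dx\ \ge\ \int_{-1}^1\int_{\Gamma_{a,s}}\varphi\,(\nu\cdot\xi)^2\,d\HH^{n-1}ds\ =\ \int_{O_a}\varphi\,\frac{(\nabla h_a\cdot\xi)^2}{|\nabla h_a|}\,dx .\qedhere$$
\end{proof}

The second result says that the forms $Q(h)$ suffice to dominate a definable Hessian.

\begin{proposition}\label{hessian}
Let $(f_a)$ be a definable family of $1$-Lipschitz functions on $\R^n$. There are a constant $C$ and finitely many definable families $h_{1,a},\dots,h_{J,a}:\R^n\to[-1,1]$ such that, for each $a$,
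$$\pm\nabla^2f_a\le C\sum_{j=1}^JQ(h_{j,a})\qquad\text{almost everywhere.}$$
\end{proposition}

To make an induction possible we consider arbitrary bounded definable maps in place of $\nabla f$.

\begin{lemma}\label{frames}
Let $b=(b_1,\dots,b_q):\R^n\to[-1,1]^q$ be a definable family. There are a constant $C$ and finitely many definable families $h_1,\dots,h_J:\R^n\to[-1,1]$ with the following property. For each parameter and almost every $x$ there exist unit vectors $\omega_1,\dots,\omega_n$ and numbers $\lambda_1,\dots,\lambda_n\ge0$ such that
\begin{enumerate}
\item[(i)] $|\det(\omega_1,\dots,\omega_n)|\ge1/C$;
\item[(ii)] each $\lambda_k\omega_k$ is either zero or one of the vectors $\nabla h_j(x)$;
\item[(iii)] $|\nabla b_i(x)\cdot\xi|\le C\sum_{k=1}^n\lambda_k|\omega_k\cdot\xi|$ for all $i$ and all $\xi\in\R^n$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $n=1$ take $h_i=b_i$ and choose at each point the largest of the $|b_i'|$. Let $n\ge2$ and assume the lemma in dimension $n-1$.

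Where $Db=0$ we take the standard basis and $\lambda_k=0$. Let $U_{i,k}$ be the open definable set of points near which $b$ is $C^1$ and at which
$$|\partial_kb_i|>\tfrac12\max_{i',k'}|\partial_{k'}b_{i'}|.$$
These finitely many sets cover almost all remaining points. As we may merge the corresponding lists of functions $h_j$, it suffices to consider $U=U_{1,n}$.

Write $x=(z,y)\in\R^{n-1}\times\R$ and define on $U$
$$c_i=\frac{\partial_yb_i}{\partial_yb_1}\in[-2,2],\qquad\beta_i=\nabla_zb_i-c_i\nabla_zb_1\in\R^{n-1},$$
so that
\begin{equation}\label{split}
\nabla b_i=c_i\nabla b_1+(\beta_i,0).
\end{equation}
By a \emph{section} we mean a definable function $\tau$ on a subset of $\R^{n-1}$ whose graph lies in $U$. Put $b^\tau(z)=b(z,\tau(z))$ on the domain of $\tau$, and $b^\tau=0$ elsewhere. Almost every point of the domain is an interior point at which $\tau$ is differentiable. There $\nabla b_i^\tau=\nabla_zb_i+\partial_yb_i\,\nabla\tau$, and therefore
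\begin{equation}\label{section}
\beta_i(z,\tau(z))=\nabla b_i^\tau(z)-c_i(z,\tau(z))\,\nabla b_1^\tau(z).
\end{equation}
The point of this identity is that $\nabla\tau$, on which we have no bound, has cancelled.

We claim that the set
$$B_z=\{\beta_i(z,y):\ 1\le i\le q,\ (z,y)\in U\}$$
is bounded for almost every $z$. Let $Y$ be the definable set of those $z$ for which it is not. By (A4) there is a definable family of sections $(\tau_R)_{R>0}$ on $Y$ with $\max_i|\beta_i(z,\tau_R(z))|\ge R$. For every cube $K\subseteq\R^{n-1}$, \eqref{section} gives
$$R\cdot\operatorname{Leb}(Y\cap K)\le3\sum_{i=1}^q\int_K|\nabla b_i^{\tau_R}|\,dz.$$
By Lemma \ref{BV} the right hand side is bounded in $R$. So $Y$ is a null set, as claimed.

A non-empty bounded set $B\subseteq\R^{n-1}$ contains $n-1$ vectors, not necessarily distinct, of which every element of $B$ is a linear combination with coefficients in $[-2,2]$. This is clear if $B=\{0\}$. Otherwise choose in $B$ a basis of its span whose volume is at least half the supremum of such volumes, and apply Cramer's rule.

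By (A4) we thus find sections $\tau_1,\dots,\tau_{n-1}$, defined wherever $B_z$ is non-empty and bounded, and definable in $a$, with the following property: every element of $B_z$ is a linear combination of the vectors $\beta_{i'}(z,\tau_l(z))$, $i'\le q$, $l\le n-1$, with coefficients in $[-2,2]$. Together with \eqref{section} this shows that, for almost every $z$, all $y$ with $(z,y)\in U$, and all $\zeta\in\R^{n-1}$,
\begin{equation}\label{fibre}
|\beta_i(z,y)\cdot\zeta|\le C\sum_{l=1}^{n-1}\sum_{i'=1}^q|\nabla b_{i'}^{\tau_l}(z)\cdot\zeta| .
\end{equation}

Apply the induction hypothesis to the bounded definable family $(b^{\tau_1},\dots,b^{\tau_{n-1}})$ on $\R^{n-1}$. It provides functions $\tilde h_j(z)$ and, for almost every $z$, vectors $\tilde\omega_k$ and numbers $\lambda_k$ for $k\le n-1$. We regard the $\tilde h_j$ as functions on $\R^n$ and add $b_1$ to the list. At $x=(z,y)\in U$ set
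$$\omega_k=(\tilde\omega_k,0)\quad(k\le n-1),\qquad\lambda_n=|\nabla b_1(x)|,\qquad\omega_n=\nabla b_1(x)/\lambda_n .$$
Then (ii) is clear. The last coordinate of $\omega_n$ has modulus at least $1/(2\sqrt n)$, which gives (i). Finally (iii) follows from \eqref{split}, \eqref{fibre} and the induction hypothesis.
\end{proof}

\begin{proof}[Proof of Proposition \ref{hessian}]
Apply Lemma \ref{frames} to $b=\nabla f$, extended by zero where $f$ is not differentiable. Fix a point $x$ near which $f$ is $C^2$ and at which (i)--(iii) hold, and put $H=\nabla^2f(x)$.

Let $v_1,\dots,v_n$ be the basis dual to $\omega_1,\dots,\omega_n$. By (i) we have $|v_k|\le C$, and by (iii) we have $|Hv_k|\le C\lambda_k$. Since $H$ is symmetric,
$$|v_l\cdot Hv_k|\le C\min(\lambda_k,\lambda_l)\le C\sqrt{\lambda_k\lambda_l}.$$
Writing $\xi=\sum_k(\omega_k\cdot\xi)v_k$, we obtain
$$|\xi\cdot H\xi|\le C\Big(\sum_k\sqrt{\lambda_k}\,|\omega_k\cdot\xi|\Big)^2\le Cn\sum_k\lambda_k(\omega_k\cdot\xi)^2 .$$
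By (ii), every non-zero term of the last sum equals $\xi\cdot Q(h_j)(x)\,\xi$ for some $j$.
\end{proof}

\section{Proof of the main Theorems}

The two propositions now combine to give the induction step.

\begin{proof}[Proof of Theorem \ref{uniform}]
For $n=1$ the derivatives $f_a'$ have uniformly bounded variation by Lemma \ref{BV}, and the assertion follows.

Let $n\ge2$ and assume the theorem in dimension $n-1$. By Lemma \ref{jump} and Proposition \ref{hessian} there are a definable family of hypersurfaces $\Gamma_a$ and definable families $h_{j,a}:\R^n\to[-1,1]$ such that
$$\pm D^2f_a\le C\sum_{j=1}^JQ(h_{j,a})\,dx+2\mu_{\Gamma_a}.$$
Apply Proposition \ref{walls} to each term on the right and add up. We obtain convex functions $\Phi_a$ with uniformly bounded Lipschitz constants and $D^2\Phi_a\ge\pm D^2f_a$. Hence
$$f_a=\tfrac12(\Phi_a+f_a)-\tfrac12(\Phi_a-f_a)$$
is the required decomposition.
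\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
$(1)\Rightarrow(2)$. Composing $f$ with the projection onto a closed ball gives a definable Lipschitz function which agrees with $f$ on that ball. So $f$ is locally DC by Theorem \ref{uniform}. A locally DC function on $\R^n$ is DC \cite{Hart59}.

We recall the classical arguments for the other two implications.

$(2)\Rightarrow(3)$ (\cite{Meye76}). We may assume that $f$ is convex, and put $S=f(X)$. Let $0=\sigma_0\le\dots\le\sigma_m=T$ be stopping times, and let $H_j$ be $\F_{\sigma_{j-1}}$-measurable with $|H_j|\le1$. Write $\Delta_j$ for increments over $[\sigma_{j-1},\sigma_j]$, and let $p_j$ be a Borel choice of a subgradient of $f$ at $X_{\sigma_{j-1}}$. Since $\Delta_jS-p_j\cdot\Delta_jX\ge0$,
$$\Big|\sum_jH_j\Delta_jS\Big|\le\Big|\sum_jH_jp_j\cdot\Delta_jX\Big|+S_T-S_0-\sum_jp_j\cdot\Delta_jX .$$
On the event $\{\sup_t|X_t|\le R\}$, whose probability is close to one for large $R$, the $p_j$ are bounded by a constant. As $X$ is a good integrator, the right hand side is bounded in probability, uniformly in all choices. So $S$ is a good integrator, and hence a semi-martingale by the Bichteler--Dellacherie Theorem (see \cite{BeSV11}).

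$(3)\Rightarrow(1)$ (compare \cite{Jose81}). Suppose that $f$ is not Lipschitz on any neighbourhood of $x_0$. Choose $x_k\ne y_k$ within distance $2^{-k}$ of $x_0$ such that $|f(x_k)-f(y_k)|\ge2^k|x_k-y_k|$. Split $[0,T[$ into a sequence of consecutive intervals. On the $k$-th interval let $X$ jump $\lceil2^{-k}/|x_k-y_k|\rceil$ times between $x_k$ and $y_k$, and put $X_T=x_0$. Then $X$ is a deterministic c\`adl\`ag path of finite variation, while $f(X)$ has infinite variation. Trading on the signs of its increments shows that $f(X)$ is not a good integrator.
\end{proof}

It remains to carry out the construction announced under Case 2.

\begin{proof}[Proof of Theorem \ref{counter}]
It suffices to take $n=3$, since in higher dimensions we can let $g$ be independent of the additional variables. We denote points of $\R^3$ by $(x,y,z)$. For $k\ge1$ put
$$x_k=\eps_k=2^{-k},\qquad N_k=4^k,\qquad r_k=64^{-k},\qquad I_k=[\tfrac34x_k,\tfrac54x_k].$$
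The intervals $I_k$ are disjoint, and $I_k$ contains $x_k+r_k[-2,N_k+2]$.

We first build the cylinders. Let $R(x)$ be equal to $r_k$ on $I_k$, affine between consecutive intervals, zero for $x\le0$, and equal to $r_1$ to the right of $I_1$. Its slopes are summable, so $\|R\|<\infty$. The function
$$G(y,t)=\sqrt{\max(t^2-y^2,\ t^2/4)}$$
is semialgebraic and Lipschitz. By Theorem \ref{uniform} and Lemma \ref{tanaka}, the function $(x,y)\mapsto G(y,R(x))$ has finite seminorm $\|\cdot\|$.

Next we add the creases. For an integer $N\ge1$ define
\begin{align*}
U_N(s,t)&=\tfrac1N\dist\big(s-t,\{0,1,\dots,N-1\}\big)+\tfrac1N\dist\big(t,\{0,\tfrac1N,\dots,1\}\big),\\
T_N(s)&=\tfrac1N\max\big(0,\min(s+2,\,N+2-s)\big),\\
W_N(s,t)&=\min\big(U_N(s,t),T_N(s)\big).
\end{align*}
The three functions of one variable which appear in $U_N$ and $T_N$ are piecewise affine. Each has slopes of modulus at most $1/N$ and at most $2N+1$ kinks. So $\sup_N\|W_N\|<\infty$ by Lemma \ref{tanaka}. With $D_N=\{i/N:0\le i\le N^2\}$ we have
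\begin{align}
&U_N(s,t)\ge\tfrac1N\dist(s,D_N)\quad\text{for all }s,t,\label{lower}\\
&\text{for each }s\in D_N\text{ there is }t\in[0,1]\text{ with }W_N(s,t)=0.\label{zero}
\end{align}
Now set
$$g(x,y)=-G(y,R(x))-\sum_{k\ge1}\eps_kr_k\,W_{N_k}\Big(\frac{x-x_k}{r_k},\frac{2y}{r_k}\Big).$$
The $k$-th term of the sum is non-negative, vanishes for $x\notin I_k$, and has seminorm at most $C\eps_k$. Hence $g(0)=0$ and $\|g\|<\infty$. By Lemma \ref{criterion}, $g$ is the difference of two convex Lipschitz functions.

\medskip

Let $F$ be the graph or the hypograph of $g$. Fix $k$ and drop the index from $\eps_k,N_k,r_k$. For $s\in[0,N]$ consider the point $P_s=(x_k+rs,0,0)$ on the axis. Let $P=(x_k+rs',rt/2,z)$ be any point of $F$. If $|s-s'|\ge2$, then $|P-P_s|\ge2r$. Otherwise $R(x_k+rs')=r$ and $|z|\ge G(rt/2,r)+\eps rW_N(s',t)$. Since $y^2+G(y,r)^2\ge r^2$ and $G(y,r)\ge r/2$, we get
\begin{equation}\label{dist}
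|P-P_s|^2\ge r^2\big(1+(s-s')^2+\eps W_N(s',t)\big).
\end{equation}
Thus $d_F(P_s)\ge r$. For $s\in D_N$, the point of the graph with $s'=s$ and $t$ as in \eqref{zero} is at distance exactly $r$ from $P_s$. So
\begin{equation}\label{grid}
d_F(P_s)=r\qquad\text{for }s\in D_N.
\end{equation}

Now let $s$ be the midpoint of two neighbouring points of $D_N$. Either $|s-s'|\ge1/(4N)$, or $s'\in[0,N]$ and $\dist(s',D_N)\ge1/(4N)$. In the second case $W_N(s',t)\ge1/(4N^2)$, by \eqref{lower} and because $T_N\ge2/N$ on $[0,N]$. In both cases the bracket in \eqref{dist} is at least $1+\eps/(16N^2)$. Therefore
\begin{equation}\label{mid}
d_F(P_s)\ge r+\frac{\eps r}{48N^2}\qquad\text{for all midpoints }s.
\end{equation}

Let $(s_j)$ be the simple random walk with steps $\pm1/(2N)$, started at $N/2\in D_N$ and stopped on hitting $\{0,N\}$. It makes $N^4$ steps on average, and exactly half of its steps start from a midpoint. By \eqref{grid} and \eqref{mid}, each of these changes the compensator of $d_F(P_{s_j})$ by at least $\eps r/(48N^2)$ in modulus. For the finite martingales $M^m=(P_{s_j})_{j=0}^m$ we obtain
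$$\lim_{m\to\infty}\TV(d_F,M^m)\ge\frac{\eps rN^2}{96},\qquad\text{while}\qquad\E|M^m_m-M^m_0|\le\frac{rN}2 .$$

Suppose that $d_F$ is DC on a ball around the origin. On a smaller ball it then has an $L$-Lipschitz control function. For large $k$ our martingales stay in that ball, so \eqref{easy} yields $L\ge\eps_kN_k/48=2^k/48$. This is impossible.
\end{proof}

\begin{remark}
The example is local, so it also yields a compact WDC set. For $K>\Lip(g)$ let
$$u(x,y,z)=\max\big(z-g(x,y),\ K|(x,y)|-1-z\big).$$
This function is DC, and none of its Clarke subgradients on $\{u=0\}$ vanishes. Thus $\{u\le0\}$ is a compact WDC set. It agrees with the hypograph of $g$ near the origin, so its distance function is not DC. The same construction works for $n>3$.

The proof also shows that $d_F$ is not DC on the $x$-axis. By \cite{CJPS80}, a function of linear Brownian motion is a semi-martingale for all starting points only if the function is DC. So the distance from a linear Brownian motion to a DC surface need not be a semi-martingale.
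\end{remark}

\section*{Appendix: Definable sets and functions}

An \emph{o-minimal structure} on the real field consists of a Boolean algebra of subsets of $\R^n$ for each $n$. These algebras contain the semialgebraic sets and are stable under products and coordinate projections, and their members in $\R$ are the finite unions of points and intervals. A function is definable if its graph is. For (A1)--(A4) we refer to \cite{Drie98, DrMi96}.

\begin{enumerate}
\item[(A1)] Sets described by first-order formulas in terms of definable sets are definable. In particular, interiors, infima, derivatives and $C^2$ loci of definable families are definable families. Definable sets and functions are Borel.
\item[(A2)] A definable set $Z$ is a finite union of definable $C^2$ manifolds, and $\dim Z$ is the largest of their dimensions. If $\dim Z\le k$, the points of $Z$ near which $Z$ is not a $k$-dimensional $C^2$ manifold form a set of dimension less than $k$. Definable maps with finite fibres preserve dimension. A definable function on an open subset of $\R^n$ is $C^2$ outside a relatively closed definable set of dimension less than $n$.
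\item[(A3)] In a definable family of subsets of $\R$ the number of connected components is bounded. For a definable family of functions on $\R$ there is a number $J$ such that each member is continuous and monotone on each interval left after removing $J$ suitable points.
\item[(A4)] (Definable choice.) If $(Z_a)$ is a definable family of non-empty sets, there is a definable map $\tau$ with $\tau(a)\in Z_a$ for all $a$.
\item[(A5)] (\cite{KuPa06}; see \cite{Kurd92} for subanalytic sets.) There is a constant $L_n$ with the following property. Every definable family $(Z_a)$ of subsets of $\R^n$ is a finite disjoint union of definable families $(P_a)$ such that any two points $x,x'\in P_a$ are joined in $P_a$ by an arc of length at most $L_n|x-x'|$.
\end{enumerate}

We used two standard consequences, whose short proofs we include.

\begin{lemma}\label{BV}
Let $h_a:\R^n\to[-1,1]$ be a definable family. The variation of $h_a$ on lines parallel to the coordinate axes is uniformly bounded. Consequently $h_a\in BV_{\mathrm{loc}}(\R^n)$, and $\sup_a\int_K|\nabla h_a|\,dx<\infty$ for every cube $K$.
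\end{lemma}

\begin{proof}
The restrictions to these lines form a definable family of functions bounded by $1$. So the first assertion follows from (A3). The others follow by Fubini's theorem.
\end{proof}

\begin{lemma}\label{jump}
Let $(f_a)$ be a definable family of $1$-Lipschitz functions on $\R^n$, $n\ge2$. There is a definable family of hypersurfaces $\Gamma_a$ such that
$$D^2f_a=\nabla^2f_a\,dx+\kappa_a\,\mu_{\Gamma_a}$$
for some Borel functions $\kappa_a$ with $|\kappa_a|\le2$.
\end{lemma}

\begin{proof}
Let $Z$ be the closed set of points near which $f$ is not $C^2$. Let $\Gamma$ be the set of points of $Z$ near which $Z$ is a hypersurface. By (A2), $Z\setminus\Gamma$ is $\HH^{n-1}$-null.

By Lemma \ref{BV} we have $\nabla f\in BV_{\mathrm{loc}}$. So $D^2f$ is a measure which does not charge $\HH^{n-1}$-null sets \cite[Lemma 3.76]{AmFP00}. Outside $Z$ it equals $\nabla^2f\,dx$. On $\Gamma$ it equals $(p^+-p^-)\otimes\nu\,\HH^{n-1}$, where $p^\pm$ are the one-sided traces of $\nabla f$ \cite[Theorem 3.77]{AmFP00}. As $D^2f$ is symmetric, $p^+-p^-$ is a multiple $\kappa\nu$ of the normal. Since $|p^\pm|\le1$, we have $|\kappa|\le2$.
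\end{proof}

\end{document}
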